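# Universality and a polynomial rate of convergence for the critical long-range percolation metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding, Fan and Huang proved that the graph distance of self-similar long-range percolation on $\mathbb Z^d$, with all nearest-neighbour edges open, converges in law after division by its median. We prove convergence at a polynomial rate, with the exact normalization $n^\theta$. We also prove universality. If the connection probabilities are asymptotic to $\beta|x|^{-2d}$, and either nearest neighbours are always joined or $d\ge2$ and the model is supercritical, then the scaling limit is the Ding–Fan–Huang metric with parameter $\beta\rho^2$. Here $\rho$ is the density of the infinite cluster.

## 1. Introduction

Let $p:\mathbb Z^d\setminus\{0\}\to[0,1]$ be invariant under the lattice symmetries, with $p(e_1)>0$ and
$$|x|^{2d}p(x)\to\beta\in(0,\infty).\tag{1}$$
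Open each edge $\{x,y\}$ independently with probability $p(x-y)$. Write $\operatorname{dist}$ for the graph distance, $\mathcal C_\infty$ for the infinite cluster, and $\rho=\mathbb P(0\in\mathcal C_\infty)$. The *range* of a pair $\{x,y\}$ is $\|x-y\|_\infty$. Put $\Lambda(t)=[-t,t]^d$.

### Previous results

The *self-similar model* has $p(e_1)=1$ and otherwise
$$p(x)=1-\exp\Big(-\beta\int_{[0,1]^d}\int_{x+[0,1]^d}|u-v|^{-2d}\,du\,dv\Big).$$
For this model Ding and Sly [DS] ($d=1$) and Bäumler [B1] (all $d$) showed that $\operatorname{dist}(0,x)$ has order $|x|^{\theta(\beta)}$, where $0<\theta(\beta)<1$. Ding, Fan and Huang [DFH1] proved that $\operatorname{dist}(\lfloor n\cdot\rfloor,\lfloor n\cdot\rfloor)$, divided by a median, converges in law to a random metric. Dimensions and geodesics of the limit were later studied in [B2, DFH2].

To my knowledge, [DFH1] is still the best convergence theorem. It gives no rate, determines the normalization only up to bounded factors, and treats one lattice kernel for each $\beta$. For $p(e_1)<1$, polynomial growth of distances on the infinite cluster is a conjecture of Bäumler [B1, §1.4].

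### New results

We use supercriticality in the following form.

**(SC)** For some $L_0$, the open edges of range at most $L_0$ form a graph with a unique infinite cluster $\mathcal C$, the *backbone*. For some $C$, each of the following events has probability $O(n^{-j})$ for every $j$:

- $\mathcal C\cap\Lambda(n)=\emptyset$;
- the cluster of $0$ in this graph is finite and has at least $n$ vertices;
- two vertices of $\mathcal C\cap\Lambda(n)$ are more than $Cn$ steps apart in $\mathcal C$.

This is trivial if $p(e_1)=1$. It also holds throughout the supercritical phase in $d\ge2$, that is, when $p=1-e^{-t\mathsf J}$ with $t>t_c(\mathsf J)$. Indeed, [B3, Theorem 1.3] says that for a symmetric irreducible $\mathsf J(x)=O(|x|^{-2d})$ and any $t>t_c$, some finite-range truncation percolates. Applied to a slightly smaller $t$, it gives a supercritical truncation. The three estimates are then standard [G, Chapters 7–8], [AP]. Those sources treat nearest-neighbour edges; for their use at finite range see [B3, §3].

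Let $[x]$ be the backbone vertex nearest to $x$, with ties broken lexicographically. Put
$$\beta^*=\beta\rho^2,\qquad \theta=\theta(\beta^*).$$
Let $\mathcal P$ be the Poisson process of edges $\{x,y\}\subset\mathbb R^d$ with intensity $\beta^*|x-y|^{-2d}$. Let $\mathsf d_s$ be Euclidean path distance with free jumps along the edges of $\mathcal P$ of Euclidean length greater than $s$.

**Theorem 1.** Assume (1) and (SC). The limit $D=\lim_j2^{j(1-\theta)}\mathsf d_{2^{-j}}$ exists almost surely, locally uniformly, and is a constant multiple of the metric of [DFH1] with parameter $\beta^*$. It can be coupled with the lattice model so that the following hold.

(a) There is a slowly varying function $a(\cdot)>0$ such that
$$n^{-\theta}\sup_{x,y\in\Lambda(n)}\Big|\frac{\operatorname{dist}([x],[y])}{a(n)}-D(x,y)\Big|\to0\quad\text{in probability.}$$
In particular, $\operatorname{dist}([n\cdot],[n\cdot])/(a(n)n^\theta)\to D$ in law, locally uniformly.

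(b) Suppose $|x|^{2d}p(x)=\beta+O(|x|^{-\gamma})$ for some $\gamma>0$. Then there are constants $a,\delta,C>0$ such that
$$\mathbb P\Big(\sup_{x,y\in\Lambda(n)}\big|\operatorname{dist}([x],[y])-aD(x,y)\big|>n^{\theta-\delta}\Big)\le Cn^{-\delta}.$$
Almost surely, the supremum is $O(n^{\theta-\delta})$.

Part (b) is new already for the self-similar model. Part (a) gives Bäumler's conjecture in the supercritical phase for $d\ge2$, and identifies the exponent.

**Corollary 2.** Assume (1) and (SC). Conditionally on $0,x\in\mathcal C_\infty$, the variables $\operatorname{dist}(0,x)/(a(|x|)|x|^{\theta(\beta\rho^2)})$ are tight in $(0,\infty)$.

The factor $\rho^2$ appears because a long edge is useful only if both its ends are otherwise attached to the infinite cluster. We do not treat $d=1$ with $p(e_1)<1$, or the percolation threshold itself.

### Inputs and method

We use two estimates for $\mathsf d=\mathsf d_1$, valid for every intensity parameter. They are [DFH1, Propositions 2.4 and 2.5], deduced there from [B1].

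- **(I1)** $\sup_{r\ge1}\mathbb E\exp(r^{-\theta}\operatorname{diam}[0,r]^d)<\infty$, where the $\mathsf d$-diameter uses only paths inside the cube.
- **(I2)** The family $r^\theta/\mathsf d(0,\Lambda(r)^c)$, $r\ge1$, is tight.

The convergence theorem of [DFH1] is used only to identify $D$ with their metric.

We compare two metrics from above and below. The gap between the two comparison constants is shown to contract each time the scale is multiplied by a fixed number $K$, as in oscillation-decay proofs of Hölder regularity. The idea of improving a comparison constant by forcing geodesics through shortcuts is due to Gwynne and Miller [GM], and was implemented with added edges in [DFH1]. Our Lemma 5 is a modification argument in the spirit of van den Berg and Kesten [BK]. It forces geodesics through the two ends of a shortcut *exactly*, which makes the gain linear in the gap.

Spatial distances below are in the sup norm. Constants $c,C$ may depend on parameters already fixed, but not on $K$ or the scale. Constants $C_K$ may depend on $K$.

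## 2. Networks and a priori estimates

### Networks

A *cell* is a cube $Q_z=z+[0,1)^d$, identified with $z\in\mathbb Z^d$. Let $\bar x$ be the cell of $x$. For a finite union of cells $V$, let $|V|$ be its number of cells and $V^j$ its enlargement by $j$ layers of cells. Put $B_z(j)=Q_z^j$ and $B=B_0(15)$.

A *network* $X$ gives each pair of points, called a *bond*, a cost $X[x,y]\in[0,\infty]$. The cost is infinite if the range exceeds $2$. A path is a finite sequence of points of finite total cost. We take paths self-avoiding, by erasing loops. Write $\bar P$ for the set of cells containing points of $P$.

For a finite set $F$ of pairs, $X^F(x,y;V)$ is the infimal cost of a path from $x$ to $y$, when steps in $F$ are free and all other steps must have both ends in $V$. We omit $F$ if it is empty and $V$ if there is no restriction. Put
$$\Delta_z^j(X)=\sup_{x,y\in B_z(2)}X(x,y;B_z(j)).$$

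**Definition.** We write $Y\preceq X$, with *radius* $j$ and *error* $U=(U_z)\ge0$, if for all $x,y,V,F$,
$$Y^F(x,y;V^j)\le X^F(x,y;V)+\sum_{z\in V}U_z+\sum_{\{u,v\}\in F}(U_{\bar u}+U_{\bar v}).$$

The pairs $F$ allow us to add longer edges later. Each cell is charged once, however often a path returns to it. We use three elementary facts.

First, it suffices to check the definition when $x$, $y$ and all ends of $F$ lie in $V$. To see this, merge consecutive free steps and drop initial and final ones.

Second, $\preceq$ is transitive. The radii add, and so do the errors, after one of them is summed over a neighbourhood of each cell.

Third, suppose $\bar x$ and $\bar y$ are joined within $V$ by pairs of $F$ and by moves of range at most $2$ between cells. Erasing loops of cells gives
$$Y^F(x,y;V^j)\le\sum_{z\in V}\Delta_z^j(Y).\tag{2}$$
In particular, $Y\preceq X$ always holds with error $\Delta^j(Y)$.

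Our random objects are translation-covariant functions of an i.i.d. field $\omega=(\omega_z)$. Such an object is *$j$-local* if its value at $z$ depends only on $\omega$ in $B_z(j)$. For a network or an edge set, the value at $z$ means the bonds or edges touching $Q_z$. *Local* means $1000$-local.

### The reference network

For $r\ge1$, let $S_r[x,y]$ equal $r^{-\theta}|rx-ry|$ if $|rx-ry|\le1$. Let it be $0$ if $\{rx,ry\}$ is an edge of $\mathcal P$ of length greater than $1$ and range at most $r$. Let it be $\infty$ otherwise. Put $W_z=\Delta_z^2(S_r)$. Let $\chi_r$ be the infimal $S_r$-cost of a path that starts in $Q_0$ and whose ends are at least $3$ apart.

**Lemma 3.** The following hold uniformly in $r\ge1$.

(a) $\mathbb Ee^{cW_0}\le2$. If $Q_0$ is divided into $j^d$ equal cubes, their largest internal $S_r$-diameter tends to $0$ in probability as $j\to\infty$.

(b) $1/\chi_r$ is tight. So is $1/S_r(u,v)$, for $u,v$ independent and uniform in a fixed box.

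(c) $\mathbb P(\mathsf d(0,\Lambda(t)^c)\le cs^\theta)\le C(s/t)^c$ for $1\le s\le t$.

*Proof.* Part (a) follows from (I1) and a union bound. The second claim in (b) follows from (I2).

For $\chi_r$, fix a small $\gamma>0$, then a large $J$, then a small $\eta$. We show that $\mathbb P(\chi_r\le\eta)\le\gamma$ implies $\mathbb P(\chi_{Jr}\le\eta)\le\gamma$. Work in unscaled units, and stop a path for $\chi_{Jr}$ when its displacement first reaches $3Jr$.

If the path uses no edge of range above $r$, it meets a $*$-connected set of at least $J$ cubes of side $r$. The translates of $\chi_r$ have finite range of dependence. By a Peierls argument, outside probability $CJ^de^{-J}\le\gamma/2$, the translate exceeds $\eta$ in half the cubes of every such set. The cost is then at least $cJ\eta r^\theta>\eta(Jr)^\theta$, since $\theta<1$.

If the path uses an edge of range above $r$, the part before or after that edge has displacement at least $Jr$. The mean number of such edges in $\Lambda(5Jr)$ is at most $CJ^d$. By the Mecke formula and (I2), the probability that such a part can cost at most $\eta(Jr)^\theta$ is below $\gamma/2$ for small $\eta$.

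The same Mecke argument covers $1\le r\le J$, because a path without edges has unscaled cost at least $3$. Induction proves (b).

For (c), put $t_0=s$. Reveal the edges touching $\Lambda(t_i)$. Let $t_i'\ge t_i$ be least such that they lie in $\Lambda(t_i')$, and put $t_{i+1}=5t_i'$. Call trial $i$ successful if both of the following hold:

- no unrevealed edge of range above $t_i'$ touches $\Lambda(t_{i+1})$;
- crossing from $\Lambda(t_i')$ to $\Lambda(t_{i+1})^c$ with the other unrevealed edges costs more than $cs^\theta$.

By (b), the conditional probability of success is bounded below. One success suffices, as one sees by following a path after its last visit to $\Lambda(t_i')$. The variables $\log(t_{i+1}/t_i)$ have uniformly exponential conditional tails. Hence $c\log(t/s)$ trials fit inside $\Lambda(t)$, outside probability $C(s/t)^c$. ∎

### Connected sets of cells

Let $\mathcal E$ be a Poisson process of edges of range greater than $1$, independent of $\omega$, with intensity at most $\beta^*|x-y|^{-2d}$. Let $X_{\mathcal E}$ be $X$ with cost $0$ given to the edges of $\mathcal E$. Cells $z,z'$ are *adjacent* if $\|z-z'\|_\infty\le2$ or an edge of $\mathcal E$ joins them. Let $\deg z$ count the ends of $\mathcal E$-edges in $Q_z$. Let $e(P)$ count the $\mathcal E$-edges used by $P$.

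The next lemma fixes constants $M$ and $p_0$, depending only on $d$ and $\beta^*$. Call $X$ *$t$-separated* if
$$\mathbb P\big(X(Q_0,B_0(5)^c)\le t\big)\le p_0,\qquad \mathbb P\big(X(u,v)\le t\big)\le p_0,$$
where $u,v$ are independent and uniform in $B_0(5)$. Given events $H_z$, call $z$ *blocking* if:

- $H_z$ occurs, and $B_z(7)$ contains at most $M$ ends of $\mathcal E$-edges;
- $X(Q_z,B_z(5)^c)>t$;
- $X(u,v;B_z(5))>t$ for all distinct ends $u,v$ of $\mathcal E$-edges.

**Lemma 4.** Let $X$, $H$ and $W\ge0$ be local. Assume that $X$ is $t$-separated, $\mathbb P(H_0)\ge1-p_0$ and $\mathbb Ee^{cW_0}\le2$. Fix $z_0$ and $n\ge1$. Outside probability $Ce^{-n}$, every connected $\Gamma\ni z_0$ with $|\Gamma|\ge n$ satisfies $\sum_\Gamma(W_z+\deg z)\le C|\Gamma|$, and at least half its cells are blocking.

On this event, every $X_{\mathcal E}$-path $P$ from $Q_{z_0}$ has at least $c|\bar P|-n$ subpaths of cost above $t$, lying in disjoint boxes $B_z(7)$ with $z$ blocking. In particular,
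$$|\bar P|+e(P)\le Ct^{-1}\operatorname{cost}(P)+Cn.\tag{3}$$

*Proof.* Adding edges only makes the first claim harder. So we may assume that the intensity equals $C\|z-z'\|_\infty^{-2d}$ on each $Q_z\times Q_{z'}$ with $z\ne z'$. Given the numbers of edges between cells, all ends are then independent and uniform in their cells.

We count connected sets through spanning trees, as in [B1]. The mean number of $j$-vertex trees containing $z_0$ is at most $C^j$. Given that a tree is present, its total degree is dominated by $2j+2\operatorname{Poi}(Cj)$. The field $W$ is finitely dependent and has an exponential moment. Chernoff bounds therefore give the bound on the sums.

Apply the degree bound to $\Gamma^7$. For large $M$, it shows that at most a quarter of the $z\in\Gamma$ have more than $M$ ends in $B_z(7)$. Given the edge numbers, each other cell fails to be blocking with probability at most $CM^2p_0$, and these events have finite range of dependence. So $j/4$ of them occur in a given set of size $j$ with probability at most $2^j(CM^2p_0)^{cj}$. For small $p_0$ this beats $C^j$.

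Now let $P$ visit a blocking cell $z$, with both ends of $P$ outside $B_z(5)$. Consider the maximal run of $X$-bonds through this visit. Either it leaves $B_z(5)$, or it joins two distinct ends of $\mathcal E$-edges inside $B_z(5)$. In both cases it contains a subpath in $B_z(7)$ of cost above $t$. Select disjoint boxes greedily. Finally, $e(P)\le\sum_{\bar P}\deg z$, and a connected set with fewer than $n$ cells can be enlarged to one with $n$ cells. ∎

By Lemma 3(b), we can fix $\eta\in(0,1)$ so that every $S=S_r$ has the following two properties.

- With probability at least $1-p_0/2$, we have $S(Q_z,B_z(5)^c)>2\eta$ for all $z\in B_0(5)$, and $S(u,v)>2\eta$ for uniform $u,v\in B_0(5)$.
- For uniform $u,v\in B$, we have $\mathbb P(S(u,v)\ge\eta)\ge1/2$.

A path from $Q_z\subset B_0(5)$ that leaves $B$ first crosses out of $B_z(5)$ within $B$. Hence $X$ is $\eta$-separated whenever
$$\mathbb P\big(X(x,y;B)\ge S(x,y)-\eta\ \text{ for all }x,y\in B\big)\ge1-p_0/2.\tag{4}$$

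## 3. Geodesics pass through favourable pairs

Let $X,Y$ be local networks, with $X$ being $\eta$-separated. Let $\xi_z$ be the supremum of the $X$-costs of bonds of range at most $2$ touching $Q_z$. Assume $\|\xi_0\|_{10d/\theta}\le C_0$. Given $h>0$ and $M_0$, call $u,v\in B_z(15)$ *favourable at $z$* if
$$Y(u,v;B_z(M_0))\le X(u,v;B_z(M_0))-h.$$
A *favourable subpath* of $P$ consists of $X$-bonds, stays in some $B_z(M_0)$, and joins a pair that is favourable at $z$. We also require both its ends to be ends of $\mathcal E$-edges used by $P$.

Let $K$ be a large power of $2$, and call the cubes $KQ_Z$ *$K$-cells*. Let $\mathcal E$ have intensity $\beta^*|x-y|^{-2d}$ on ranges in $(1,K']$, where $K'\ge\sqrt K$. Let $N(x,y;V)$ be the least size of a connected set of cells in $V$ containing $\bar x$ and $\bar y$.

**Lemma 5.** Given $C_0$ and $\pi>0$, fix any sufficiently large $M_0$. Suppose a uniform pair in $B$ is favourable at $0$ with probability at least $\pi$. Then for $n\ge1$ the following holds outside probability $CK^{2d}e^{-cn}$.

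For every union $V\subset KB_0(3)$ of $K$-cells, every path in $V$ from $x$ to $y$ of cost at most $X_{\mathcal E}(x,y;V)+1$ has at least $cN(x,y;V)-Cn$ disjoint favourable subpaths.

The constants do not depend on $X$, $Y$ or $h$.

*Proof.* **Step 1: funnels.** Call $B_z(M_0)$ the *moat* of $z$, and $Q_{z+2M_0e_1}$ its *hub*. Call $z$ a *funnel* for an edge set if:

1. $X(B_z(15),B_z(M_0)^c)>20\sqrt{M_0}$, and $\xi\le\sqrt{M_0}$ on $B_z(3M_0)$.
2. Exactly one edge touches the moat. It joins a point $v\in B_z(15)$ to the hub.
3. Each cell of $B_z(M_0+2)\setminus B_z(M_0)$ is joined to the hub by an edge.
4. The points $u$ for which $u,v$ is favourable at $z$ fill a fraction at least $\pi/4$ of $B_z(15)$.

Condition 1 has probability at least $1-\pi/4$ for large $M_0$. This follows from the moment bound and from (3), used with $\mathcal E=\emptyset$ and with $n$ a small multiple of $M_0$. So for uniform $v$, conditions 1 and 4 hold with probability at least $\pi/2$.

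The edges are independent of $\omega$. Thus, for $M_1\ge4M_0$, a cell is a funnel for the edges of range at most $M_1$ with probability at least some $\pi_0>0$ that does not depend on $M_1$. Fix $M_1$ so large that $M_0^dM_1^{-d}$ is much smaller than $\pi_0$.

In a cube of large side $s$, at least $\pi_0s^d/2$ of these funnels have $B_z(3M_0)$ inside the cube, except with probability $e^{-cs^d}$. This is the large deviation bound for finitely dependent variables. The number of longer edges touching the cube is Poisson with mean at most $Cs^dM_1^{-d}$. Each of their ends spoils at most $(2M_0+1)^d$ funnels. So at least $\pi_0s^d/4$ funnels survive, except with probability $Ce^{-cs^d}$.

**Step 2: blocks.** Divide space into *blocks* of side $L$, a large fixed power of $2$. Divide these into *sub-blocks* of dyadic side $s\asymp L^{\theta/4}$. A block is *tame* if $\xi\le L^{\theta/8}$ on it. Colour each edge with both ends in one block red with probability $L^{-2d}$. All other edges are blue.

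Let $X_L$ be $X$ with the edges of range at most $L$ added and with space rescaled by $L$. Build $S_L$ from a Poisson process with the same edges of range in $(1,L]$. A path visiting $j$ unit cells yields an $S_L$-path of cost at most $CjL^{-\theta}$. By (3), with probability tending to $1$ as $L\to\infty$,
$$X_L(x,y;B)\ge cL^\theta S_L(x,y)-C\log^2L\qquad(x,y\in B).$$
By (4), $X_L$ is $L^{3\theta/4}$-separated for large $L$.

Apply Lemma 4 to $X_L$, with blocks as cells and with the edges of range above $L$. Let $H_Z$ say that every block in $B_Z(7)$ has these properties:

- it is tame and contains no red edge;
- each of its sub-blocks contains $B_z(3M_0)$ for more than $M(2M_0+1)^d$ funnels $z$, for the edges of range at most $L$.

By Step 1 and the moment bound, $\mathbb P(H_Z)\to1$. Fix $L$ large. Let $\Omega$ be the event that Lemma 4 holds for all starting blocks in $KB_0(3)$.

Call a block *ready* if it is tame and each of its sub-blocks contains $B_z(3M_0)$ for some funnel $z$ for the blue edges. If $Z$ is blocking, then all blocks in $B_Z(7)$ are ready and contain no red edge.

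**Step 3: sprinkling.** An *entrance* is a pair $\{u,w\}$ in a tame block with the following property. The block contains $B_z(3M_0)$ for a blue funnel $z$, the point $u$ is as in condition 4, and $w$ is outside the moat. Call a red edge *active* if it is an entrance and is the only red edge in its block. Let $\mathcal E_0$ be $\mathcal E$ without its active edges.

Condition on $\omega$ and on the coloured set $\mathcal E_0$. Let $\nu$ be the red intensity; its mass in a block is at most $1$. The blocks without red $\mathcal E_0$-edges receive active edges independently. Such a block receives one in a given set $A$ of its entrances with probability
$$\frac{\nu(A)}{1+\nu(\text{all its entrances})}\ge\frac{\nu(A)}2.$$

Fix $V$ and lattice points $x,y\in V$ joined by a path in $V$. Active edges can be bypassed inside their blocks, so we can choose an $X_{\mathcal E_0}$-path $P_0$ in $V$ from $x$ to $y$ that is optimal up to $1$. It visits $j\ge L^{-d}N(x,y;V)$ blocks.

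On $\Omega$, Lemma 4 gives at least $cj-n$ subpaths of cost above $L^{3\theta/4}$. They lie in disjoint groups of $15^d$ ready blocks without red edges. Single steps there cost at most $L^{\theta/8}$. By erasing loops of blocks, each subpath contains two points $y_1,y_2$ in one block with cost at least $cL^{3\theta/4}$ between them. The existence of this many such pairs is determined by the conditioning.

Consider an entrance with $u$ in the sub-block of $y_1$ and $w$ in that of $y_2$. It joins $y_1$ to $y_2$ within their block at cost at most $2sL^{\theta/8}$, so it saves at least $1$. These entrances have $\nu$-measure at least $c$, and savings in different blocks add up. A Chernoff bound and a union bound give, outside probability $CK^{2d}e^{-cn}$, both $\Omega$ and
$$X_{\mathcal E}(x,y;V)\le X_{\mathcal E_0}(x,y;V)-cN(x,y;V)+Cn\tag{5}$$
for all such $V,x,y$.

**Step 4: conclusion.** Let $P$ be a path as in the statement. Keep only the part between its first and last visits to tame blocks. On $\Omega$, this discards fewer than $n$ blocks at each end, so it lowers $N$ by at most $Cn$. If no tame block is visited, then $N\le Cn$ and there is nothing to prove.

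The new ends can be moved to lattice points at bounded cost. Each active edge can be bypassed at cost at most $L^2$. So (5) forces $P$ to use at least $cN-Cn$ active edges.

Consider one of them, $\{u,w\}$, whose moat contains neither end of $P$. Follow $P$ from $u$ away from $w$ until it leaves the moat. If it left by an $X$-bond, this part would cost more than $20\sqrt{M_0}$. But the exit point can be reached through $v$ and the hub at cost at most $18\sqrt{M_0}$, which contradicts near-optimality. So $P$ leaves by the edge at $v$, and its part from $u$ to $v$ is favourable. Different active edges lie in different blocks, so these subpaths are disjoint. ∎

## 4. One renormalization step

Let $q=\lceil d\log K\rceil$. Let $\mathcal E$ now have intensity $\beta^*|x-y|^{-2d}$ on ranges in $(1,K]$, and define
$$X^+[x,y]=K^{-\theta}X_{\mathcal E}[Kx,Ky].$$
Let $W$ be as in Lemma 4. Fix $\pi$, and $M_0$ as in Lemma 5.

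**Proposition 6.** Let $X,Y,U$ be local, with $X$ being $\eta$-separated. Suppose $Y\preceq X$ with radius $50$ and error $U$, where $\|U_0\|_q\le\epsilon$. Suppose either that $h=0$, or that $h,\epsilon\le1$ and the following hold for some $\mu\in(0,1]$:

- $\mu X$ is $\eta$-separated;
- bonds of range at most $2$ touching $Q_z$ cost at most $W_z+U_z$, in both $\mu X$ and $Y$;
- a uniform pair in $B$ is favourable for $X,Y,h$ with probability at least $\pi$.

Then for large $K$,
$$(1+\kappa h)Y^+\preceq(1+C\epsilon)X^+$$
with radius $1$ and an error $U^+$ satisfying $\|U_0^+\|_q\le K^{-\theta/2}(\epsilon+h)$. Here $\kappa\in(0,1)$ does not depend on $K$. The variable $U_Z^+$ is a covariant function of $\omega$ in $KB_Z(4)$ and of the edges touching that box.

*Proof.* Put $n=q^3$. We treat edges of range above $K/n^2$ as additional free pairs. This multiplies the final error at $Z$ by one plus their number of ends in $KQ_Z$. That factor is independent of everything else and has $L^q$-norm at most $Cn^{2d}$. From now on, $\mathcal E$ contains only the remaining edges.

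**Large errors.** Put
$$\Xi_Z=\sum_{z\in KB_Z(3)}U_z\mathbf 1_{U_z>3\epsilon}(1+\deg z).$$
Each term is nonzero with probability at most $3^{-q}\le K^{-d}$. By finite dependence, the number of nonzero terms is a sum of boundedly many binomials of bounded mean. So its $L^q$-norm is at most $Cq$. Let $\mathcal N_z$ count the nonzero terms at distance above $2000$ from $z$. Bounding the sum by its largest term times the number of nonzero terms gives
$$\Xi_Z^q\le\sum_zU_z^q(1+\deg z)^q(\mathcal N_z+C)^q.$$
The three factors are independent, and $K^{d/q}\le e$. Hence
$$\|\Xi_Z\|_q\le Cq^2\epsilon.\tag{6}$$

**Good $K$-cells.** Call $Z$ *good* if the following hold within $KB_Z(3)$:

- (3) holds for all paths, with $t=\eta$;
- $\sum_\Gamma W_z\le C|\Gamma|+Cn$ for all connected $\Gamma$;
- if $h>0$, the conclusion of Lemma 5 holds for $\mu X,\mu Y,\mu h$.

Put $I_Z=\sum_{z\in KB_Z(3)}(1+W_z+\deg z)$. By Cauchy–Schwarz,
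$$\|I_Z\mathbf 1_{Z\text{ bad}}\|_q\le CqK^d\big(CK^{2d}e^{-cn}\big)^{1/(2q)}\le1.$$
Therefore
$$E_Z=(\epsilon+h)(n+I_Z\mathbf 1_{Z\text{ bad}})+\Xi_Z\qquad\text{satisfies}\qquad\|E_Z\|_q\le Cn(\epsilon+h).$$

**Cutting a path.** Let $V$ be a union of $K$-cells containing $x$, $y$ and the ends of $F$. Let $f_Z$ count the ends of $F$ in $KQ_Z$, and put $E=\sum_{KQ_Z\subset V}(1+f_Z)E_Z$. Let $P$ be a path within $1$ of optimal for $X_{\mathcal E}^F(x,y;V)$.

Delete its $F$-steps. Cut what remains into pieces $P_i$, ending a piece when its displacement first reaches $K$. Call such pieces *full*. Assign each piece to the $K$-cell $Z$ of its last point; the piece then lies in $KB_Z(3)$. At most $1+f_Z$ of the pieces assigned to $Z$ are not full.

Let $N_i$ be the value of $N$ between the ends of $P_i$ in $V\cap KB_Z(3)$. Each piece is optimal up to $1$ in this domain. A full piece has $|\bar P_i|\ge N_i\ge n^2/3$. So for full pieces, the terms $Cn$ in the three good properties can be absorbed by changing constants.

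Let $\Sigma$ be the sum of $N_i$ over the pieces assigned to good cells. For bad $Z$, count each cell and edge of $KB_Z(3)$ just once. We obtain
$$\epsilon\big(|\bar P|+e(P)+|F|\big)\le C\epsilon\operatorname{cost}(P)+CE.$$
We also obtain $G$ disjoint favourable subpaths, where $hG\ge ch\Sigma-CE$. If $h=0$, take $G=0$.

**Comparison.** Let $\mathsf Y$ be the $Y_{\mathcal E}^F$-distance from $x$ to $y$ within $V$ enlarged by one layer of $K$-cells. Apply $Y\preceq X$ on $\bar P$. As free pairs take $F$, the $\mathcal E$-edges of $P$, and the $G$ favourable pairs. Then replace each favourable pair by a $Y$-path in its box $B_z(M_0)$.

The ends of the favourable pairs are distinct ends of edges of $P$. Splitting $U_z$ at the level $3\epsilon$ therefore gives
$$\mathsf Y\le(1+C\epsilon)\operatorname{cost}(P)-ch\Sigma+CE.\tag{7}$$

If $h>0$, we also apply (2), with $\Delta_z^2(Y)\le3(W_z+U_z)$. Use the union of the connected sets realizing $N_i$ for the good pieces and the sets $\bar P_i$ for the others. The pairs of $F$ and the $\mathcal E$-edges in $V$ are free. Since $\epsilon,h\le1$, this gives
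$$h\mathsf Y\le Ch\Sigma+CE.\tag{8}$$
Adding a small multiple $\kappa$ of (8) to (7) yields
$$(1+\kappa h)\mathsf Y\le(1+C\epsilon)\operatorname{cost}(P)+CE.$$
Take the infimum over $P$, rescale, and restore the longer edges. The error has $L^q$-norm at most $CK^{-\theta}n^{2d+1}(\epsilon+h)$, which suffices for large $K$. ∎

## 5. Iteration

Put $r_k=K^k$, and from now on write $S_k$ for $S_{r_k}$. Let $\mathcal E_k$ consist of the edges of $\mathcal P$ of range in $(r_k,r_{k+1}]$, rescaled by $1/r_k$. With these edges, $S_{k+1}=S_k^+$.

Suppose that for all large $k$ we have an i.i.d. field $\omega^k$ and a network $T_k$ with the following properties. Here $0<\sigma\le\theta/4$ and $\zeta_k=r_k^{\sigma-\theta}$.

**(H0)** $S_k$ and $T_k$ are $20$-local for $\omega^k$. The variable $\omega_Z^{k+1}$ includes $\omega^k$ on $KQ_Z$. The process $\mathcal E_k$ is independent of $\omega^k$, and $K^{-1}\mathcal E_k$ is $20$-local for $\omega^{k+1}$.

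**(H1)** $T_k$ is $r_k^\sigma\zeta_k$-separated, and $\Delta_0^2(T_k)$ is a bounded random variable.

**(H2)** At level $k+1$ there is a $20$-local set of *defective* cells, of density at most $\alpha_k$, where $\alpha_k\to0$. If $V$ contains no defective cell, then
$$T_{k+1}^F(x,y;V^{20})\le(T_k^+)^F(x,y;V)+\zeta_k(|V|+|F|),$$
and the same holds with $T_{k+1}$ and $T_k^+$ exchanged.

**(H3)** $\big\|\big(\Delta_0^3(T_{k+1})-K^{-\theta}\sum_{z\in KB_0(2)}\Delta_z^K(T_k)\big)_+\big\|_q\le C_K\zeta_k$.

**Proposition 7.** There is $K=K(d,\beta^*)$ for which (H0)–(H3) imply the following. For large $k$ there are $0<a_k<A_k$ such that
$$T_k/A_k\preceq S_k,\qquad S_k\preceq T_k/a_k,\tag{9}$$
with radius $22$ and $100$-local errors of $L^q$-norm at most $K^{-\theta/3}g_k$. Here $\lambda_k=\log(A_k/a_k)$ and $g_k=\min(\lambda_k,1)$.

Moreover, $\lambda_k\to0$ and $|\log(a_{k+1}/a_k)|\le g_k$. If $\alpha_k$ decays geometrically, so does $\lambda_k$.

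*Proof.* Assume (9) at level $k$, and drop the index. Steps 1–3 pass to level $k+1$. Step 4 starts and closes the induction.

**Step 1: bounded bonds.** For a network $X$ and pairs of range at most $2$, put
$$\hat X[x,y]=X\big(x,y;B_{\bar x}(24)\cup B_{\bar y}(24)\big).$$
Then $\hat X\le X$, and $X\preceq\hat X$ with radius $24$ and no error. Unrestricted distances are unchanged.

So (9) holds for $\hat S,\hat T$ with radius $46$ and a common error $U$ of norm at most $\epsilon=CK^{-\theta/3}g$. We take $U_z$ to be the sum of both old errors over $B_z(24)$. Bonds of range at most $2$ touching $Q_z$ then cost at most $W_z+U_z$, in both $\hat S$ and $\hat T/A$. By (9), Markov's inequality and (4), both $S$ and $T/a$ are $\eta$-separated for large $K$.

**Step 2: one of the two constants improves.** Put $h=\eta g/4$.

*Suppose (4) fails for $T/A$.* Then with probability above $p_0/2$, some $x,y\in B$ satisfy $T(x,y;B)/A<S(x,y)-\eta$. Divide $B$ into small cubes of a fixed size. By Lemma 3(a), with probability at least $1-p_0/4$, they all have internal $S$-diameter at most $\eta/20$ and $\sum_BU_z\le\eta/20$. On both events, (9) gives
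$$T(u,v;B^{22})/A\le S(u,v)-\eta/2$$
for all $u,v$ in the small cubes of $x$ and $y$.

So, for any $M_0\ge37$, a uniform pair is favourable for $X=\hat S$, $Y=\hat T/A$ with probability at least some constant $\pi\in(0,1/4]$. This constant depends only on $d$ and $\beta^*$. We use it to fix $M_0$, and then $K$. Proposition 6 applies with $\mu=1$.

*Suppose (4) holds for $T/A$.* Then $T/A$ is $\eta$-separated. For uniform $u,v\in B$, put $s=\hat S(u,v;B_0(M_0))$ and $t=\hat T(u,v;B_0(M_0))$. With probability at least $1/2$ we have $s\ge\eta$, and then
$$t\le\sqrt{aA}\,s\ \Longrightarrow\ t/A\le s-h,\qquad\quad t\ge\sqrt{aA}\,s\ \Longrightarrow\ s\le t/a-h.$$
One of the two conclusions has probability at least $1/4$. For the first, Proposition 6 applies as before. For the second, it applies with $X=\hat T/a$, $Y=\hat S$ and $\mu=a/A$.

In every case, apply Proposition 6 with $h=0$ to the other comparison. After removing the hats we have
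$$T_k^+/A'\preceq S_{k+1},\qquad S_{k+1}\preceq T_k^+/a',$$
with radius $2$ and errors of norm at most $CK^{-\theta/2}g$. For large $K$ and a constant $\kappa_1\in(0,1/2]$,
$$\log(A'/a')\le\lambda-\log(1+\kappa h)+2\log(1+C\epsilon)\le\lambda-\kappa_1g.$$
Both $|\log(a'/a)|$ and $|\log(A'/A)|$ are at most $g/2$.

**Step 3: replacing $T_k^+$ by $T_{k+1}$.** Take a path with free pairs $F$, for either network, and follow it from the start. When it first enters a defective cell $Z$ of its domain, jump directly to its last point in $Z$. Declare this jump and the two adjacent steps free, and continue.

This creates at most three new free pairs per defective cell $Z$, all inside $B_Z(2)$. Every remaining paid step avoids the defective cells, so (H2) applies.

For the upper comparison, first use $T_k^+/A'\preceq S_{k+1}$. Then perform this operation and use (H2). Finally replace each new pair by a $T_{k+1}$-path of cost at most $\Delta_Z^3(T_{k+1})$. By (H3), (9) and (6),
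$$A^{-1}\big\|\mathbf 1_{Z\text{ defective}}\Delta_Z^3(T_{k+1})\big\|_q\le CK^{-\theta}q^2\epsilon+C_K\big(\alpha_k^{1/(2q)}+\zeta_k/A\big).$$

For the lower comparison, perform the operation on a $T_{k+1}$-path. Use (H2) and then $S_{k+1}\preceq T_k^+/a'$. Replace each new pair by an $S_{k+1}$-path, whose cost is controlled by Lemma 3(a).

We obtain (9) at level $k+1$ with constants $a',A'$ and radius $22$. The errors are $100$-local and have norm at most
$$CK^{-\theta/2}g_k+C_K\big(\alpha_k^{1/(2q)}+\zeta_k/a_k\big).\tag{10}$$

**Step 4: the induction.** Take $k_0$ large, and put $t=r_{k_0}^\sigma\zeta_{k_0}/\eta$. By (H1), $T_{k_0}/t$ is $\eta$-separated. By (2), $S_{k_0}\preceq T_{k_0}/t$ with error $W$, whose norm is at most $Cq$.

Apply Proposition 6 with $h=0$, followed by the lower comparison in Step 3. This gives the second relation in (9) at level $k_0+1$, with $a_{k_0+1}=t/(1+Cq)$. Its error has norm at most $CqK^{-\theta/2}+o_{k_0}(1)\le K^{-\theta/3}$. The first relation follows from (2) and (H1), on taking $A_{k_0+1}\ge3a_{k_0+1}$ large enough. Thus (9) holds with $g=1$.

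Set $a_{k+1}=a'$ at each later step. Since $a_{k+1}\ge a_k/2$ and $K^{2\sigma-\theta}\le1/2$, we always have $a_k\ge r_k^\sigma\zeta_k/C_K$. So the second term of (10) is at most
$$\tau_k=C_K\big(\alpha_k^{1/(2q)}+r_k^{-\sigma}\big).$$
Choose $k_0$ so that $K^\theta\tau_k\le1$ for $k\ge k_0$, and set
$$\lambda_{k+1}=\max(\lambda_k-\kappa_1g_k,\ K^\theta\tau_k),\qquad A_{k+1}=a_{k+1}e^{\lambda_{k+1}}\ge A'.$$
Increasing $A'$ preserves the comparison. Also $g_{k+1}\ge\max(g_k/2,K^\theta\tau_k)$, so (10) is at most $K^{-\theta/3}g_{k+1}$. This closes the induction. The recursion for $\lambda_k$ gives the remaining claims. ∎

## 6. The lattice model

We now construct the coupling and verify (H0)–(H3), with $K$ as in Proposition 7.

Choose $\beta'$ so large that the open edges of range above some constant are dominated by the edges between unit cells of a Poisson process with parameter $\beta'$. Put $\sigma=\min(\theta,\theta(\beta'))/4$. For large $r=r_k$, put $R=Kr$ and $m=\lceil r^{\sigma/10}\rceil$.

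At scale $r$, call an edge *short* if its range is at most $m^2$, and *long* otherwise. A vertex is *$r$-anchored* if its cluster of short open edges has at least $m$ vertices. This is decided within distance $m^3$. Backbone vertices are anchored.

A *chain* is a sequence of distinct oriented long open edges, such that the end of each and the start of the next lie in one unanchored short-edge cluster.

**Lemma 8.**

(a) The following event $\mathcal G$ fails with probability $O(r^{-j})$ for every $j$. Each point of $RB_0(10)$ is within distance $m$ of a vertex anchored at both scales $r$ and $R$. Any two vertices of this box that are anchored at either scale and at most $m^5$ apart are joined by at most $m^6$ open edges, each of range at most $m^3$.

(b) $|\mathbb P(0\text{ is }r\text{-anchored})-\rho|\le C/m$.

(c) Let $J=\lceil20d/\sigma\rceil$. Outside probability $C_K/m$, every chain starting in $\Lambda(20R)$ has fewer than $J$ edges, and at most one of range above $r^{3/4}$. If its first edge has range above $r$, it has no second edge.

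*Proof.* By (SC) and Borel–Cantelli, for large $j$ there are backbone vertices within $\sqrt j$ of $(j,\dots,j)$, and consecutive ones are joined in $O(\sqrt j)$ steps. So the positive orthant contains an infinite path of edges of range at most $L_0$. By the Harris inequality and $p(e_1)>0$, such a path starts at the origin with positive probability. The same holds in every orthant.

Partition the lattice into boxes of side $s=\lfloor m^{1/(2d)}\rfloor$. Explore the short-edge cluster of $0$, one edge at a time, until $m$ vertices are found. When the first vertex of a box is found, no edge inside that box has been examined. Reveal those edges. By the orthant bound, with conditional probability at least $c$, this vertex has a range-$L_0$ cluster of size at least $cs$.

If $0$ is anchored, there are at least $\sqrt m$ such trials, all within $\Lambda(m^3)$. Large range-$L_0$ clusters belong to the backbone, by (SC). So, except with superpolynomially small probability, an anchored origin is joined to the backbone by at most $m$ short edges. Apply this at both scales, together with (SC) and a union bound. This proves (a).

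It also shows that an anchored vertex lies in a finite cluster with superpolynomially small probability. Conversely, an unanchored vertex of $\mathcal C_\infty$ has a long edge attached to its short-edge cluster. This has probability at most $Cm\cdot m^{-2d}\le C/m$, which proves (b).

For (c), condition on the short edges. Extending a chain by one edge multiplies its expected count by at most $C/m$. If the new edge must have range above $r^{3/4}$, the factor is at most $Cmr^{-3d/4}$. The three kinds of forbidden chains therefore have expected counts at most $C_Kr^dm^{-J}$, $C_Km^2r^{-d/2}$ and $C_K/m$. ∎

### The networks

Let $x_r$ be the nearest $r$-anchored vertex within distance $m$ of $x$, with ties broken lexicographically. For a pair of range at most $2r$, let $w_r[x,y]$ be the least length of an open path from $x_r$ to $y_r$ that uses edges of range at most $r$ and stays within $3r$ of $\{x,y\}$. If the vertices or the path do not exist, use the default value $(9r)^d$. Longer bonds have infinite cost. Put
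$$T_k[x,y]=r^{-\theta}w_r[rx,ry].$$
On $\mathcal G$, the default value is not used in $RB_0(6)$, at either scale. There, every network path expands into an open path with no more edges than its cost.

### The coupling

Below the starting scale, take $\mathcal P$ independent of the lattice model. Suppose $\omega^k$ has been constructed, and that it determines the lattice and Poisson edges of range at most $r$.

Represent each lattice pair $\{z,z'\}$ of range in $(r,R]$ by a new Poisson count of mean $-\log(1-p(z-z'))$. The edge is open when the count is positive. Divide space into cubes of dyadic side $\ell\in[m^4,2m^4)$. For two such cubes $I,I'$, let $\mathsf n_{II'}$ be the sum of the counts over pairs of $r$-anchored vertices. Given $\omega^k$, these sums are independent Poisson variables, with some means $\mu_{II'}$.

Let $\nu_{II'}$ be the mean number of edges of range in $(r,R]$ that $\mathcal P$ should have between $I$ and $I'$. Thin or augment $\mathsf n_{II'}$ to a Poisson variable $\mathsf n'_{II'}$ of mean $\nu_{II'}$. Place that many edges independently, according to the required intensity. The resulting process has the correct law and is independent of $\omega^k$.

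Assign each new random variable to the $R$-cell of the lexicographically first vertex or cube involved. This defines $\omega^{k+1}$, and (H0) holds.

By Lemma 8(b) and a variance bound, the fraction of anchored vertices in $I$ differs from $\rho$ by at most $Cm^{-1/2}$ in $L^1$. Pairs of cubes straddling the range cutoffs contribute at most $C_K\ell/r$ to the total mean. So, with $\varepsilon(r)=\sup_{|x|>r}\big||x|^{2d}p(x)-\beta\big|$,
$$\sum_{I\subset RB_0(10)}\sum_{I'}\mathbb P(\mathsf n_{II'}\ne\mathsf n'_{II'})\le\sum_{I\subset RB_0(10)}\sum_{I'}\mathbb E|\mu_{II'}-\nu_{II'}|\le C_K\big(\varepsilon(r)+m^{-1/2}\big).\tag{11}$$
This is where $\beta^*=\beta\rho^2$ is used.

### Verification of (H1)

Boundedness is clear. A $w_r$-path of cost at most $r^{2\sigma}$ uses no default bond, so it expands into an open path. By domination, it gives a path of cost at most $Cr^{2\sigma}=o(r^{\theta(\beta')})$ in the continuum model with parameter $\beta'$, using edges of range at most $r+1$. Lemma 3(b) and (I2) for that model give the required separation.

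### Verification of (H2)

Call the cell $0$ at level $k+1$ non-defective if the following local conditions hold. Define the other cells by translation.

- **(D1)** $\mathcal G$ occurs.
- **(D2)** For $s\in\{r,R\}$, every self-avoiding open path from $RB_0(10)$ with edges of range at most $s$ and no $s$-anchored interior vertex has diameter below $2s$.
- **(D3)** On every self-avoiding open path in $RB_0(10)$ between $r$-anchored vertices, each edge of range above $r$ has $r$-anchored ends.
- **(D4)** $\mathsf n_{II'}=\mathsf n'_{II'}$ for all $I\subset RB_0(10)$ and all $I'$, and these numbers sum to at most $m$.

In (D2), the long edges of the path form a chain. So Lemma 8(c) bounds the diameter by $r+J(r^{3/4}+m^3)<2r$ at scale $r$, and likewise at scale $R$. A violation of (D3) gives a two-edge chain whose first edge has range above $r$. Together with (11), this shows
$$\alpha_k\le C_K\big(\varepsilon(r)+m^{-1/2}\big).\tag{12}$$

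Cutting an open path at its anchored vertices, (D2) gives the following.

**Cutting rule.** For $s\in\{r,R\}$, an open path in $RB_0(10)$ between $s$-anchored vertices, with edges of range at most $s$, yields a $w_s$-path whose cost is at most its length.

Work in unscaled units. Let $V$ be a union of non-defective $R$-cells. As in Section 2, we may assume that it contains $x$, $y$ and the ends of $F$. Move each of these points by at most $m$ to a vertex anchored at both scales. Let $\mathsf L$ be the lattice distance between the moved $x$ and $y$ within $V^4$, using edges of range at most $R$ and with the moved pairs free.

Take a path in $V$ for either $T_k^+$ or $T_{k+1}$. Expand its bonds into open paths. By (D4), each Poisson edge of range in $(r,R]$ can be replaced by an open edge with anchored ends between the same two cubes. There are at most $m|V|$ such replacements. By (D1), each replacement and each moved point costs $O(m^6)$. So $\mathsf L$ is at most the unscaled network distance plus $Cm^7(|V|+|F|)$.

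Conversely, take a self-avoiding path realizing $\mathsf L$. The cutting rule at scale $R$ turns it into a $T_{k+1}$-path. By (D3) and (D4), its edges of range above $r$ can instead be replaced by Poisson edges. The cutting rule at scale $r$ then turns it into a $T_k^+$-path. Both paths lie in $V^5$, and the added cost is again at most $Cm^7(|V|+|F|)$. Since $Cm^7\le r^\sigma$, this proves (H2).

### Verification of (H3)

On $\mathcal G$, for $z\in KB_0(2)$ and $x,y\in rB_z(2)$, expanding a path gives
$$w_R[x,y]\le w_r(x,y;rB_z(K))+2m^6.$$
Sum this along a self-avoiding sequence of neighbouring $r$-cells. Off $\mathcal G$, use the deterministic bound $(9R)^d$ on bond costs and Lemma 8(a).

## 7. Proofs of the main results

### Removing the truncation

Let $r=r_k$ be so large that $A_k\le2a_k$. Take $n\ge m$ and $r'$ with $\max(2n,r^{0.9})\le r'\le r/10$. Let $\Delta$ be the internal $\mathsf d$-diameter of $\Lambda(2n)$. Let $\mathsf e$ be $r^\theta$ times the sum over $B_0(3)$ of both errors in (9), so that $\mathbb E\mathsf e\le C\lambda_kr^\theta$.

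Assume that:

- $\mathsf d(0,\Lambda(r')^c)>3\Delta+3\mathsf e$;
- no open edge of range above $r$ touches $\Lambda(2r')$;
- the events in Lemma 8(a) and (c) hold, and $[x]$ is within $m$ of $x$ for all $x\in\Lambda(n)$.

The last two conditions fail with probability at most $C(r'/r)^d+C_K/m$.

Let $x,y\in\Lambda(2n)$ be backbone vertices. Nearly optimal $\mathsf d$-paths between them stay in $\Lambda(r')$. So the first relation in (9) gives
$$\operatorname{dist}(x,y)\le A_k(\mathsf d(x,y)+\mathsf e)\le2a_k(\Delta+\mathsf e).\tag{13}$$

Follow a lattice geodesic from $x$ until it reaches either $y$ or an anchored vertex outside $\Lambda(r')$. Cut this part at its anchored vertices. By Lemma 8(c), an edge of range above $r$ in one of the pieces would touch $\Lambda(2r')$, so there is none. The part therefore yields a $w_r$-path in $rB_0(3)$.

If it ended outside $\Lambda(r')$, the second relation in (9) would make its length greater than $2a_k(\Delta+\mathsf e)$. This contradicts (13). So it ends at $y$, and $\operatorname{dist}(x,y)\ge a_k(\mathsf d(x,y)-\mathsf e)$. Hence
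$$\sup_{x,y\in\Lambda(n)}\big|\operatorname{dist}([x],[y])/a_k-\mathsf d(x,y)\big|\le C(\lambda_k\Delta+\mathsf e+m).\tag{14}$$

*The general case.* Put $a(t)=a_k$ for $r_k\le t<r_{k+1}$. This function is slowly varying, because $a_{k+1}/a_k\to1$. For a large constant $J_1$, take $r'=J_1n$ and $r\in[J_1^2n,KJ_1^2n)$. Let $n\to\infty$ and then $J_1\to\infty$. By (I1), (I2) and (14), Theorem 1(a) holds with $\mathsf d$ in place of $D$ in its displayed limit.

*The polynomial case.* By (12) and Proposition 7, $\lambda_k\le Cr_k^{-c}$ and $a_k=a+O(r_k^{-c})$ for some $a>0$. Take $r'=n^{1+\upsilon}$ and $r\asymp n^{1+2\upsilon}$, with $\upsilon>0$ small. Outside polynomially small probability,
$$\mathsf e\le n^{\theta-\upsilon},\qquad\Delta\le n^\theta\log^2n,\qquad\mathsf d(0,\Lambda(r')^c)\ge n^{\theta+\theta\upsilon/2}.$$
These follow from Markov's inequality, (I1) and Lemma 3(c), respectively. So (14) gives the bound in Theorem 1(b) with $\mathsf d$ in place of $D$.

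### Construction of $D$

Fix $s>1$. Define $T_k$ like $S_k$, but using only the edges of length above $s$. Then $T_k\ge S_k$, and $T_{k+1}=T_k^+$ for large $k$. So (H0)–(H3) hold with no defective cells.

The argument just given applies, with every point regarded as anchored. It gives a constant $a_s>0$ such that $|\mathsf d_s-a_s\mathsf d|\le n^{\theta-\delta}$ on $\Lambda(n)^2$, outside probability $Cn^{-\delta}$.

Put $D_\varepsilon=\varepsilon^{\theta-1}\mathsf d_\varepsilon$ and $c_s=a_ss^{\theta-1}$. Scale invariance of $\mathcal P$ gives
$$\mathbb P\Big(\sup_{\Lambda(n)^2}|D_{s\varepsilon}-c_sD_\varepsilon|>n^\theta(\varepsilon/n)^\delta\Big)\le C(\varepsilon/n)^\delta.\tag{15}$$
By (I1) and (I2), the variables $D_\varepsilon(0,e_1)$, $\varepsilon\le1$, are tight in $(0,\infty)$. By (15), for each $j$ the ratio $D_{s^j\varepsilon}(0,e_1)/D_\varepsilon(0,e_1)$ tends to $c_s^j$ in probability as $\varepsilon\to0$. Tightness forces $c_s=1$.

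Take $s=2$ and sum (15) over $\varepsilon=2^{-j}$. Then $D_{2^{-j}}$ converges almost surely and locally uniformly to a limit $D$, and
$$\mathbb P\Big(\sup_{\Lambda(n)^2}|\mathsf d-D|>Cn^{\theta-\delta}\Big)\le Cn^{-\delta}.$$
This lets us replace $\mathsf d$ by $D$ in both cases above, after decreasing $\delta$. The almost sure bound in (b) follows from Borel–Cantelli along powers of $2$.

For every $s>1$, (15) gives $D_{s2^{-j}}\to D$. Hence $D(s\cdot,s\cdot)$ has the law of $s^\theta D$, and the convergence in law in (a) follows. Finally, [DFH1, Theorem 1.5] states that $\mathsf d_{1/n}$, divided by its median, converges to their metric. So that metric is a constant multiple of $D$. This proves Theorem 1. ∎

### Proof of Corollary 2

By the Harris inequality, $\mathbb P(0,x\in\mathcal C_\infty)\ge\rho^2$. The variable $\operatorname{dist}(x,[x])\mathbf 1_{x\in\mathcal C_\infty}$ is finite, by uniqueness of the infinite cluster, and its law does not depend on $x$. By scaling and rotation invariance, $|x|^{-\theta}D(0,x)$ has the law of $D(0,e_1)$, which lies in $(0,\infty)$. Now apply Theorem 1(a). ∎
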